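\documentclass[english]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}

\title{Surface Classes on Fano Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A very general complete intersection of quadrics contains a surface of odd degree only if it contains a plane. Hence the integral Hodge conjecture, which is now known for curves on all rationally connected varieties, fails for surfaces on some Fano complete intersections in every dimension at least $5$. It also fails for $k$--cycles, for all $n^{\varepsilon}\le k<\frac12\dim X$, on Fano complete intersections $X\subset\PP^n$ whose index is asymptotic to their dimension. In both cases there are examples over $\QQ$.
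\end{abstract}

\maketitle

\section{Introduction}

For $k=1$, the following question was raised by Voisin \cite{voisin} and by Koll\'ar \cite{kollarportugaliae}, who asked moreover that the curves be rational.

\begin{question}\label{general}
Let $X$ be a smooth projective rationally connected variety over $\CC$. Do the $k$--dimensional subvarieties of $X$ generate the group of integral Hodge classes in $H_{2k}(X,\ZZ)$?
\end{question}

Zong \cite{zong} showed that, up to algebraic equivalence, rational curves generate all curves on $X$. Tian and Zong \cite{cycle} obtained the same for rational equivalence. The case $k=1$ has recently been settled in full.

\begin{theorem}[\cite{huwu,tianxu}, see also \cite{ihc}]
On a smooth projective rationally connected variety $X$ over $\CC$, rational curves generate $H_2(X,\ZZ)$.
\end{theorem}

For $k\ge 2$ the earlier results are of two kinds:
\begin{itemize}
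\item There are counterexamples on specially constructed varieties. One can blow up projective space along a subvariety that violates the integral Hodge conjecture \cite{soulevoisin}, or use unramified cohomology, as Colliot-Th\'el\`ene and Voisin \cite{ctv} and Schreieder \cite{schreieder} did.
\item For several classical Fano varieties of Picard number one the answer is positive. This is so for cubic fourfolds \cite{voisin} and Gushel--Mukai fourfolds \cite{perry}.
\end{itemize}
The most basic rationally connected varieties are the Fano complete intersections. For them, below the middle dimension, Question \ref{general} takes an elementary form (Lemma \ref{lefschetz}).

\begin{question}\label{fano}
Let $X\subset\PP^n$ be a smooth Fano complete intersection and let $2k<\dim X$. Is the greatest common divisor of the degrees of the $k$--dimensional subvarieties of $X$ equal to $1$?
\end{question}

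Without the Fano hypothesis the answer is negative, by Koll\'ar's examples of curves on hypersurfaces of large degree \cite{trento} and their refinements \cite{totaro,paulsen}. Those hypersurfaces are of general type, and we know of no published counterexample among Fano complete intersections.

Our main theorem determines exactly what happens for surfaces on a very general intersection of quadrics.

\begin{theorem}\label{maintheorem}
Let $X\subset\PP^n_{\CC}$ be a very general complete intersection of $c\ge2$ quadrics. The following are equivalent:
\begin{enumerate}
\item $X$ contains a surface of odd degree;
\item $X$ contains a plane;
\item $n\ge 2c+2$.
\end{enumerate}
\end{theorem}

Such an $X$ is Fano as soon as $n\ge 2c$, of index $n+1-2c$. So the Fano varieties of index $1$ and $2$ in this series answer Question \ref{fano} negatively in the first possible case, $k=2$. The essential implication in Theorem \ref{maintheorem} is the case $q=2$ of the next statement.

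\begin{theorem}\label{bounded}
Let $q>1$ be a power of a prime $p$. Let $X\subset\PP^n_{\CC}$ be a very general complete intersection, at least $c\ge1$ of whose equations have degree divisible by $q$. Then $p$ divides the degree of every subvariety of $X$ of dimension at least
$$\max\{\,q(q-1),\ n+1-cq\,\}.$$
\end{theorem}

If $X$ is cut out by $c$ equations of degree $q$, this bound depends only on $q$ and on the index of $X$, and not on $\dim X$. One might expect a large index to repair the integral Hodge conjecture. It does not, even when the index is asymptotic to the dimension.

\begin{theorem}\label{largeindex}
For every integer $m\ge2$ and every $\varepsilon>0$ there are $\delta>0$ and $n_0$ with the following property. Let $n\ge n_0$, and let $X\subset\PP^n_{\CC}$ be a very general complete intersection. Assume that for each prime $p$ dividing $m$, at least $n^{1-\delta}$ of the equations of $X$ have degree divisible by $p$. Then $m$ divides the degree of every subvariety of $X$ of dimension at least $n^{\varepsilon}$.
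\end{theorem}

Here is the idea of the proofs. As in \cite{trento}, it suffices to prove the divisibility on one specialization $Y$ of $X$, which may be very singular. We choose $Y$ stable under a torus $T$. Because $T$ is connected, any subvariety of $Y$ can be moved to a $T$--invariant cycle of the same degree, a principle due to Hirschowitz \cite{hirschowitz}, see also \cite{fmss}. We then retain only the invariance under a finite subgroup $G\subset T$. The gain is that $G$ preserves many more linear subspaces than $T$ does. Suppose that $\Lambda$ is a $G$--stable linear subspace of codimension $k$, and that $m$ divides the size of every $G$--orbit in $Y\cap\Lambda$. Then $m$ divides the degree of every $G$--invariant $k$--cycle on $Y$.

The existence of $Y$ and $\Lambda$ becomes a problem in additive combinatorics: we need many weights for the variables, and a small set of weights for the equations which contains enough averages of congruent variable weights. For Theorem \ref{bounded} the weights fill an interval. For Theorem \ref{largeindex} they are lattice points in a ball of large dimension. That choice is borrowed from constructions of Behrend \cite{behrend} and of Alon, Moitra and Sudakov \cite{ams}.

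The specialization can be taken over a finite field. As in \cite{totaro}, this yields examples over $\QQ$: the divisibility statements above hold for a Zariski dense set of complete intersections defined over $\QQ$, and for all their complex subvarieties. In terms of Hodge classes we obtain:

\begin{corollary}\label{hodge}
\begin{enumerate}
\item Let $N\ge5$. A very general $N$--dimensional Fano complete intersection of quadrics of index $1$ or $2$ violates the integral Hodge conjecture for $k$--cycles for every $k$ with $2\le k<N/2$. Every smooth one of index at least $3$ satisfies it for $2$--cycles.
\item Fix $m\ge2$ and $\varepsilon>0$. For all large $n$ there is a smooth Fano complete intersection $X\subset\PP^n$ of index at least $(1-\varepsilon)n$ with the following property. For every $k$ with $n^\varepsilon\le k<\frac12\dim X$, the algebraic classes form a subgroup of index divisible by $m$ in the group $H_{2k}(X,\ZZ)\cong\ZZ$ of Hodge classes.
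\item In both cases there are counterexamples defined over $\QQ$.
\end{enumerate}
\end{corollary}

\section{Preliminaries}

Subvarieties are closed and integral, and are taken over an algebraically closed field. A property holds for a \emph{very general} complete intersection of a given multidegree if it holds outside a countable union of proper closed subsets of the space of equations.

\begin{definition}
Let $K$ be an algebraically closed field. A closed subset $Y\subset\PP^n_K$ is \emph{$(k,m)$--divisible} if $m$ divides the degree of every $k$--dimensional subvariety of $Y$.
\end{definition}

Cutting a subvariety with a hyperplane that does not contain it gives a cycle of the same degree. Hence a $(k,m)$--divisible set is $(k',m)$--divisible for all $k'\ge k$.

\begin{lemma}\label{lefschetz}
Let $X\subset\PP^n_\CC$ be a smooth complete intersection and let $2k<\dim X$. The degree is an isomorphism $H_{2k}(X,\ZZ)\to\ZZ$, and every class in this group is a Hodge class. The index of the subgroup of algebraic classes is divisible by $m$ if and only if $X$ is $(k,m)$--divisible.
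\end{lemma}

\begin{proof}
The first assertion is the Lefschetz hyperplane theorem. Every class is therefore a rational multiple of the class of a linear section, so it is a Hodge class. The last assertion follows from the first.
\end{proof}

\begin{definition}
Fix $n$ and a multidegree $(d_1,\dots,d_s)$ with $s\le n$. We write $\mathcal{A}$ for the affine space over $\ZZ$ which parametrizes tuples $f=(f_1,\dots,f_s)$ of forms of these degrees in $x_0,\dots,x_n$. For a point $f$ of $\mathcal{A}$ with values in a field $K$, we write $V(f)\subset\PP^n_{\overline K}$ for its zero set. Some of the $f_i$ may be zero, and $V(f)$ need not have codimension $s$.
\end{definition}

We will use two further known results. The first is part of \cite[Th\'eor\`eme 2.1]{dm}. It is stated there for general equations, and it extends to all equations because the Grassmannian is proper.

\begin{theorem}[\cite{dm}]\label{planes}
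Let $X\subset\PP^n_\CC$ be defined by $s$ equations of degrees $d_1,\dots,d_s\ge2$. If
$$(k+1)(n-k)\ \ge\ \sum_{i=1}^s\binom{d_i+k}{k}\qquad\text{and}\qquad n\ge 2k+s,$$
then $X$ contains a $k$--plane.
\end{theorem}

The second is Hoeffding's inequality.

\begin{theorem}[\cite{hoeffding}]\label{tail}
Let $\xi$ be a sum of $r$ independent random variables with values in $[0,L]$, and let $\mu$ be its mean. For $t>0$, each of the events $\xi\ge\mu+t$ and $\xi\le\mu-t$ has probability at most $\exp\bigl(-2t^2/(rL^2)\bigr)$.
\end{theorem}

\section{Proof of the Main Theorems}

We begin with the specialization argument of \cite{trento}, carried out over $\ZZ$.

\begin{lemma}\label{specialization}
Fix $n$, a multidegree, $k$ and $m$. Assume that for each prime power $m'$ dividing $m$ there are infinitely many primes $\ell$ for which some $f\in\mathcal{A}(\FF_\ell)$ has $(k,m')$--divisible zero set. Then a very general complex complete intersection of this multidegree is $(k,m)$--divisible. So is $X_\CC$, for a Zariski dense set of smooth complete intersections $X$ of this multidegree defined over $\QQ$.
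\end{lemma}

\begin{proof}
Consider the countably many numerical polynomials $P(t)=e\,t^k/k!+\cdots$ of degree $k$ with $m\nmid e$. The relative Hilbert scheme of subschemes of the universal zero scheme with Hilbert polynomial $P$ is projective over $\mathcal{A}$. So its image $B_P\subset\mathcal{A}$ is closed. If $f\in\mathcal{A}(\CC)$ lies in no $B_P$, then $V(f)$ is $(k,m)$--divisible.

For the prime powers $m'$ dividing $m$, choose distinct primes $\ell_{m'}$ and points $f_{m'}\in\mathcal{A}(\FF_{\ell_{m'}})$ as in the hypothesis. Let $\Sigma\subset\mathcal{A}(\ZZ)$ be the set of points which reduce to $f_{m'}$ modulo $\ell_{m'}$ for every $m'$. By the Chinese remainder theorem $\Sigma$ is a coset of a subgroup of finite index. In particular it is Zariski dense in $\mathcal{A}_\CC$.

Let $f\in\Sigma$, and suppose that the generic point of the section $f\colon\operatorname{Spec}\ZZ\to\mathcal{A}$ lies in some $B_P$. Then the whole section lies in $B_P$. Choose $m'$ with $m'\nmid e$. The set $V(f_{m'})$ supports a subscheme with Hilbert polynomial $P$, hence a $k$--cycle of degree $e$. This contradicts the choice of $f_{m'}$.

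Thus the points of $\Sigma$, viewed in $\mathcal{A}(\CC)$, lie in no $B_P$. It follows that every $(B_P)_\CC$ is a proper closed subset of $\mathcal{A}_\CC$, which is the first assertion. For the second, intersect $\Sigma$ with the dense open set of smooth complete intersections.
\end{proof}

The next lemma is the source of all the divisibility. Let $K$ be an algebraically closed field, and let $T=\Gm^r$ act on $\PP^n_K$ with weights $w_0,\dots,w_n\in\ZZ^r$, that is,
$$t\cdot[x_0:\dots:x_n]=[t^{w_0}x_0:\dots:t^{w_n}x_n].$$

\begin{lemma}\label{orbits}
Let $Y\subset\PP^n_K$ be a $T$--stable closed subset and $G\subset T(K)$ a finite subgroup. Let $l_1,\dots,l_k$ be linear forms, each of which is zero or an eigenvector of $G$. If $m$ divides the cardinality of every $G$--orbit in $Y\cap\{l_1=\dots=l_k=0\}$, then $Y$ is $(k,m)$--divisible.
\end{lemma}

\begin{proof}
Let $Z\subset Y$ be a subvariety of dimension $k$. The closure of the $T$--orbit of $[Z]$ in the Hilbert scheme of $Y$ is projective. By Borel's theorem \cite[Theorem 10.4]{borel} it contains a fixed point of $T$. Let $\gamma_k$ be the $k$--cycle of the corresponding subscheme. It is $G$--invariant and has degree $\deg Z$.

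By descending induction on $j$, we construct $G$--invariant $j$--cycles $\gamma_j$ of degree $\deg Z$ supported on $Y\cap\{l_{j+1}=\dots=l_k=0\}$. Suppose that $\gamma_j$ is given, with $j\ge1$, and write
$$\gamma_j=\sum_{O}a_O\sum_{W\in O}[W],$$
where $O$ runs over the $G$--orbits of components of $\gamma_j$. A linear form which is an eigenvector of $G$ vanishes identically on all members of $O$ or on none of them.

If $l_j$ does not vanish on the members of $O$, let $H_O=\{l_j=0\}$. If it does, let $H_O$ be a coordinate hyperplane which does not contain them. In both cases $H_O$ is a $G$--stable hyperplane, it meets every $W\in O$ properly, and $l_j$ vanishes on $W\cap H_O$. Therefore
$$\gamma_{j-1}=\sum_{O}a_O\sum_{W\in O}H_O\cdot[W]$$
has the required properties.

Finally $\gamma_0$ is an integral combination of $G$--orbits in $Y\cap\{l_1=\dots=l_k=0\}$. So $m$ divides $\deg\gamma_0=\deg Z$.
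\end{proof}

We now turn this into a condition on weights alone.

\begin{definition}\label{datum}
Let $q\ge2$. A \emph{weight system} of degree $q$ and size $(n,c,k)$ consists of an integer $r\ge1$ and three lists, in which repetitions are allowed:
$$w_0,\dots,w_n\in\ZZ^r,\qquad s_1,\dots,s_c\in\ZZ^r,\qquad \chi_1,\dots,\chi_k\in(\ZZ/q)^r.$$
To a nonempty subset $I\subset\{0,\dots,n\}$ we attach three numbers:
\begin{itemize}
\item $e(I)$, the number of indices $\alpha$ such that $qs_\alpha=w_{i_1}+\dots+w_{i_q}$ for some $i_1,\dots,i_q\in I$, not necessarily distinct;
\item $\lambda(I)$, the number of indices $\beta$ such that $\chi_\beta\equiv w_i \pmod q$ for some $i\in I$;
\item $o(I)$, the order of the subgroup of $(\ZZ/q)^r$ generated by the differences $w_i-w_j$ with $i,j\in I$.
\end{itemize}
The weight system is \emph{$m$--admissible} if
$$e(I)+\lambda(I)\ \ge\ |I|$$
for every nonempty $I$ such that $m\nmid o(I)$.
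\end{definition}

Deleting some of the $w_i$ preserves admissibility.

\begin{proposition}\label{criterion}
Assume that there is an $m$--admissible weight system of degree $q$ and size $(n,c,k)$. Fix a multidegree in which at least $c$ of the degrees are divisible by $q$. Then for every sufficiently large prime $\ell$ there is a point $f\in\mathcal{A}(\FF_\ell)$ such that $V(f)$ is $(k,m)$--divisible.
\end{proposition}

\begin{proof}
Give the variable $x_i$ the weight $w_i$. Let $E$ be the vector space over $\QQ$ of tuples $(g_1,\dots,g_c,l_1,\dots,l_k)$, where
\begin{itemize}
\item $g_\alpha$ is a linear combination of the monomials of degree $q$ and weight $qs_\alpha$;
\item $l_\beta$ is a linear combination of the variables $x_i$ with $w_i\equiv\chi_\beta\pmod q$.
\end{itemize}
Let $O_I\subset\PP^n$ be the set of points whose nonzero coordinates are exactly those indexed by $I$. Let $F$ be the union of the $O_I$ with $m\nmid o(I)$. If $I'\subset I$ then $o(I')$ divides $o(I)$. Hence $F$ is a union of coordinate subspaces, and we regard it as a closed subscheme of $\PP^n_\ZZ$.

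A monomial is nonzero at a point $x\in O_I$ exactly when all its variables are indexed by $I$. The forms $g_\alpha$ and $l_\beta$ have independent coefficients, so their vanishing at $x$ imposes $e(I)+\lambda(I)$ independent linear conditions on $E$. If $m\nmid o(I)$, this number exceeds $\dim O_I=|I|-1$. The incidence variety in $O_I\times E$ then has dimension less than $\dim E$. It follows that a general member of $E$ has no common zero on $F_{\overline\QQ}$.

Fix such a member with integer coefficients. Its zero scheme on $F$ is projective over $\ZZ$ with empty generic fiber, so its fiber over $\FF_\ell$ is empty for all large $\ell$. Take such a prime $\ell\nmid q$ and work over $K=\overline{\FF}_\ell$.

The set $Y=\{g_1=\dots=g_c=0\}$ is $T$--stable. Let $G=\mu_q(K)^r\subset T(K)$; its character group is $(\ZZ/q)^r$. Each $l_\beta$ is zero or an eigenvector of $G$. The stabilizer in $G$ of a point of $O_I$ is the common kernel of the characters $w_i-w_j$ with $i,j\in I$, so the orbit of that point has $o(I)$ elements. Since $Y\cap\{l_1=\dots=l_k=0\}$ does not meet $F$, all its orbits have cardinality divisible by $m$. By Lemma \ref{orbits}, $Y$ is $(k,m)$--divisible.

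Order the degrees so that $q$ divides $d_1,\dots,d_c$. Put $f_\alpha=g_\alpha^{d_\alpha/q}$ for $\alpha\le c$ and $f_\alpha=0$ for $\alpha>c$. Then $V(f)=Y$.
\end{proof}

It remains to construct admissible weight systems. The first one has $r=1$.

\begin{lemma}\label{interval}
Let $q>1$ be a power of a prime $p$. Let $c\ge1$, $k\ge q(q-1)$ and $n+1\le cq+k$. Then there is a $p$--admissible weight system of degree $q$ and size $(n,c,k)$.
\end{lemma}

\begin{proof}
We may assume that $n+1=cq+k$. Put $k'=k-q(q-1)$ and $b=c+q-1$, so that $n+1=qb+k'$. We choose the three lists as follows.
\begin{itemize}
\item There are $qb$ \emph{main} variables, with the weights $i+j$ for $1\le i\le b$ and $0\le j\le q-1$. There are $k'$ further variables, of weight $0$.
\item The $s_\alpha$ are the $c$ integers $q,q+1,\dots,b$.
\item Among the $\chi_\beta$, each nonzero class modulo $q$ occurs $q-1$ times, and the zero class occurs $q-1+k'$ times.
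\end{itemize}
Write $u^+=\max\{u,0\}$. If $a$ is the weight of a main variable, then the number of main variables of weight $a$ is
\begin{equation}\label{multiplicity}
q-(q-a)^+-(a-b)^+.
\end{equation}
Indeed, among $j=0,\dots,q-1$ we must exclude those with $j\ge a$ and those with $j<a-b$.

Since $o(I)$ is a power of $p$, we have $p\nmid o(I)$ exactly when the weights in $I$ are all congruent modulo $q$. Let $I$ be such a set, and suppose first that it consists of main variables. Let $a_1<\dots<a_t$ be the distinct weights in $I$, and put
$$\eta=(q-a_1)^++(a_t-b)^+.$$
By \eqref{multiplicity} we have $|I|\le qt-\eta$. Now consider $a_t$ together with the numbers
$$\frac{(q-v)a_u+va_{u+1}}{q},\qquad 1\le u<t,\quad 0\le v<q.$$
These are $q(t-1)+1$ distinct numbers in $[a_1,a_t]$. Each is an average of $q$ weights from $I$, and each is an integer because the $a_u$ are congruent modulo $q$. At most $\eta$ integers of $[a_1,a_t]$ lie outside $[q,b]$. Therefore
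$$e(I)\ \ge\ q(t-1)+1-\eta\ \ge\ |I|-(q-1).$$
As $\lambda(I)\ge q-1$, this is the required inequality.

If $I$ contains one of the further variables, then $\lambda(I)=q-1+k'$. The set $I$ contains at least $|I|-k'$ main variables, and the estimate above, applied to these if there are any, gives $e(I)\ge|I|-k'-(q-1)$. Again $e(I)+\lambda(I)\ge|I|$.
\end{proof}

For the second weight system we let $r$ grow. It rests on the strict convexity of the Euclidean norm: an average of two distant points of a ball lies well inside the ball, and in large dimension few points do.

\begin{lemma}\label{ball}
Let $p$ be a prime, $a\ge1$ and $\varepsilon>0$. There is a $\delta>0$ such that, for all large $n$, there is a $p^a$--admissible weight system of degree $p$ and size $(n,c,k)$ with $c\le n^{1-\delta}$ and $k\le n^\varepsilon$.
\end{lemma}

\begin{proof}
Put $b=p^{a-1}$. Fix an integer $R\ge3$ with $12p\le R^{\varepsilon/2}$, and let $\delta=1/(R^4\log R)$. Given $n$, let $r$ be the least integer with $R^r\ge2(n+1)$. Then $R^r<2R(n+1)$.

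Let $Q=\{0,\dots,R-1\}^r$, and let $\mu$ be the mean value of $\|w\|^2=\sum_j w(j)^2$ over $w=(w(1),\dots,w(r))\in Q$. Put
$$W=\{w\in Q:\|w\|^2<\mu+r\},\qquad S=\{w\in Q:\|w\|^2\le\mu-r\}.$$
Theorem \ref{tail}, with $L=R^2$ and $t=r$, shows that each of $Q\setminus W$ and $S$ has at most
$$R^r\exp(-2r/R^4)=R^{r(1-2\delta)}$$
elements. In particular $|W|\ge R^r/2\ge n+1$ for large $n$. We choose the three lists as follows.
\begin{itemize}
\item The $w_i$ are $n+1$ distinct points of $W$.
\item The $s_\alpha$ are the points of $S$, each repeated $b$ times.
\item The $\chi_\beta$ are the elements of $(\ZZ/p)^r$, each repeated $12^rb$ times.
\end{itemize}
For large $n$ the sizes are as claimed:
\begin{align*}
c&=b\,|S|\ \le\ b\,\bigl(2R(n+1)\bigr)^{1-2\delta}\ \le\ n^{1-\delta},\\
k&=b\,(12p)^r\ \le\ b\,\bigl(2R(n+1)\bigr)^{\varepsilon/2}\ \le\ n^\varepsilon.
\end{align*}

We need two observations. First, let $w$ and $w'=w+pv$ be points of $W$, with $v\in\ZZ^r$ and $\|v\|^2\ge2r$. The lattice point $w+v=\frac1p\bigl((p-1)w+w'\bigr)$ lies in $Q$, and
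$$\|w+v\|^2=\frac{p-1}{p}\|w\|^2+\frac1p\|w'\|^2-(p-1)\|v\|^2<\mu+r-2r.$$
Hence $w+v\in S$. Second, an integer vector satisfies $\sum_j|v(j)|\le\|v\|^2$. So the number of $v\in\ZZ^r$ with $\|v\|^2<2r$ is at most
$$\sum_{v\in\ZZ^r}2^{\,2r-\sum_j|v(j)|}=4^r\,3^r=12^r.$$

Now let $I$ be nonempty with $p^a\nmid o(I)$. Then $o(I)\le b$, so the weights in $I$ lie in at most $b$ classes modulo $p$. Choose $I'\subset I$ with $|I'|\ge|I|/b$ whose weights lie in a single class, and fix one of these weights $w$. The weights in $I'$ have the form $w+pv$ with distinct $v\in\ZZ^r$. By the two observations, at least $|I'|-12^r$ of the points $w+v$ belong to $S$. Each of them is an average of $p$ weights from $I$, and so contributes $b$ to $e(I)$. Thus
$$e(I)\ \ge\ b\,(|I'|-12^r)\ \ge\ |I|-12^rb.$$
Since $\lambda(I)\ge12^rb$, the weight system is $p^a$--admissible.
\end{proof}

The results of the introduction follow by combining these steps.

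\begin{proof}[Proof of Theorem \ref{bounded}]
Let $k=\max\{q(q-1),\,n+1-cq\}$. Lemma \ref{interval} gives a $p$--admissible weight system of degree $q$ and size $(n,c,k)$. By Proposition \ref{criterion} and Lemma \ref{specialization}, $X$ is $(k,p)$--divisible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
If $n\ge2c+2$, then $3(n-2)\ge6c$ and $n\ge c+4$, so $X$ contains a plane by Theorem \ref{planes}. A plane is a surface of odd degree. If $n\le2c+1$, then $\max\{2,\,n+1-2c\}=2$, and Theorem \ref{bounded} with $q=2$ shows that every surface in $X$ has even degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{largeindex}]
Apply Lemma \ref{ball} to each prime power $p^a$ dividing $m$, and let $\delta$ be the least of the resulting constants. For large $n$, Proposition \ref{criterion} shows that the hypothesis of Lemma \ref{specialization} holds with $k=\lceil n^\varepsilon\rceil$. Hence $X$ is $(\lceil n^\varepsilon\rceil,m)$--divisible.
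\end{proof}

\begin{proof}[Proof of Corollary \ref{hodge}]
The intersections of quadrics of dimension $N$ and index $1$ or $2$ are those with $(n,c)=(2N,N)$ or $(2N-1,N-1)$. A very general one is $(k,2)$--divisible for all $k\ge2$, by Theorem \ref{maintheorem}. If the index is at least $3$ and $N\ge5$, there is a plane by Theorem \ref{planes}. So (1) follows from Lemma \ref{lefschetz}.

For (2), apply Theorem \ref{largeindex} and Lemma \ref{lefschetz} to $c=\lceil n^{1-\delta}\rceil$ equations of degree $m$. The index $n+1-cm$ is asymptotic to $n$. Assertion (3) is the last part of Lemma \ref{specialization}.
\end{proof}

\begin{remark}
The smallest case of Corollary \ref{hodge} is the Fano fivefold cut out by four quadrics in $\PP^9$. Here the variables have weights $1,2,2,3,3,4,4,5,5,6$, and $Y$ is defined by general quadrics of weights $4,6,8,10$. The involution $-1\in\Gm$ has two eigenspaces $\PP^4$, and $Y$ meets each of them in a finite set. One linear form on each eigenspace avoids these points, and the involution acts freely on the resulting section of $Y$.
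\end{remark}

\begin{remark}
By Theorem \ref{planes}, for fixed $d$ a Fano complete intersection of $c$ hypersurfaces of degree $d$ in $\PP^n$ contains linear spaces whose dimension grows like $(n/c)^{1/(d-1)}$. So when $c$ is about $n^{1-\delta}$, a lower bound on the dimension by a power of $n$, as in Theorem \ref{largeindex}, cannot be avoided. We make no claim that our value of $\delta$ is close to the best one.
\end{remark}

\begin{remark}
Two natural problems are not settled here. First, the method needs many equations, and the theorems above say nothing about Question \ref{fano} for hypersurfaces. Second, we do not know whether Theorem \ref{maintheorem} extends to all $k\ge3$, that is, whether a very general intersection of quadrics which contains a $k$--dimensional subvariety of odd degree must contain a $k$--plane.
\end{remark}

\end{document}
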